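\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Exc}{Exc}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{pinnedproblem}[subsection]{Pinned Interval Problem}
\newtheorem{maintheorem}[subsection]{Main Theorem}
\newtheorem{localization}[subsection]{Localization}
\newtheorem{combs}[subsection]{Combs}
\newtheorem{iteration}[subsection]{Iteration}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Intervals in pinned distance sets]{Intervals in pinned distance sets, and the exponent $(d+1)/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

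\begin{abstract}
We show that Falconer's exponent $d/2$ is the wrong one for intervals in pinned distance sets. For every $d\ge 2$ there is a compact subset of $\R^d$ of Hausdorff dimension $(d+1)/2$ all of whose pinned distance sets are nowhere dense. More generally, a set of dimension $s\ge1$ can have a $(d+1-s)$-dimensional set of such pins, and for $s>(d+3)/2$ we prove that this is the exact maximum. The same construction shows that the Peres--Schlag estimate for projections onto lines with empty interior is sharp, and gives the exact thresholds for intervals in pinned and unpinned sets of dot products.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a strong form of Falconer's distance problem, which asks that the distances from a single point fill out an interval. Katz and Tao \cite{KT} identified half-dimensional subrings of $\R$ as the obstruction to progress on the distance problem and on Furstenberg sets. That obstruction has since been removed \cite{EM,Bo}, the planar Furstenberg problem has been solved \cite{RW}, and a proof of Falconer's conjecture appeared this year \cite{OA}. We show that for intervals a ring does get in the way. It is the ring of rationals with odd denominator, and it produces counterexamples half a dimension above Falconer's exponent.

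We fix some notation before stating the results.

\subsection{Notation}

Throughout, $d\ge2$ and $\dim$ is Hausdorff dimension. We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on all fixed data but not on the large parameter of the argument ($n$ or $R$). Balls are open, and $\lambda B$ is the concentric dilate of $B$. We put $e(\theta):=e^{2\pi i\theta}$, and write points of $\R^d$ as $y=(y',y_d)$ with $y'\in\R^{d-1}$.

For $0<s<m$ and a distribution $u$ on $\R^m$ we use the Sobolev norm
$$\|u\|_s^2:=\int_{\R^m}|\hat u(\xi)|^2(1+|\xi|)^{s-m}\,d\xi .$$
It increases with $s$ and is at most $\|u\|_{L^2}^2$. For a compactly supported finite measure it is finite exactly when the $s$-energy is finite.

A \emph{density} is a non-negative function in $C_c^\infty(\R^m)$.

\begin{definition}
A density $\mu'$ is an \emph{$(s,\eta)$-refinement} of a density $\mu$ if $\supp\mu'\subset\supp\mu$ and $\|\mu'-\mu\|_s\le\eta$.
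\end{definition}

\subsection{The interval problem for distance sets}

For $E\subset\R^d$ and $x\in\R^d$, define the distance set and the pinned distance set by
$$\Delta(E):=\{|x-y|:x,y\in E\},\qquad \Delta_x(E):=\{|x-y|:y\in E\}.$$
Falconer \cite{Fa} proved that $\Delta(E)$ has positive measure when $E$ is compact and $\dim E>(d+1)/2$. He also constructed sets of dimension $d/2$ for which it has measure zero. According to \cite{OA} (see also \cite{BIY,ILLLR}), the true threshold is $d/2$.

Less is known about intervals. Mattila and Sj\"olin \cite{MS} showed that $\Delta(E)$ contains one when $\dim E>(d+1)/2$. For pinned sets, write
$$\Exc(E):=\{x\in\R^d:\Delta_x(E)\text{ has empty interior}\}.$$
Peres and Schlag \cite{PS} proved that
\begin{equation}\label{ps}
\dim\Exc(E)\le d+2-\dim E .
\end{equation}
Thus some $x\in E$ has an interval in $\Delta_x(E)$ once $\dim E>(d+2)/2$. Borges, Foster, Ou and Palsson \cite{BFOP} lowered this threshold to $7/4$ for $d=2$ and to $12/5$ for $d=3$. To our knowledge, no counterexample of dimension greater than $d/2$ was known, so the following question was open.

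\begin{pinnedproblem}\label{problem}
If $E\subset\R^d$ is compact and $\dim E>d/2$, must $\Delta_x(E)$ contain an interval for some $x\in E$?
\end{pinnedproblem}

\subsection{The main result}

The answer is negative in every dimension.

\begin{maintheorem}\label{main}
Let $1\le s,t\le d$ with $s+t=d+1$. There are compact sets $E,F\subset\R^d$ with $\dim E=s$ and $\dim F=t$ such that
\begin{equation}\label{avoid}
|x-y|\ne|x-z|\qquad\text{for all }x\in F,\ y\in E,\ z\in\Q^d .
\end{equation}
When $s=t$ one can take $F=E$. Conversely, no compact sets with $\dim E+\dim F>d+1$ satisfy \eqref{avoid}.
\end{maintheorem}

For fixed $x$ the numbers $|x-z|$, $z\in\Q^d$, are dense in $[0,\infty)$, and $\Delta_x(E)$ is compact. Hence we have

\begin{corollary}\label{cor}
For every $d\ge2$ there is a compact set $E\subset\R^d$ of dimension $(d+1)/2$ such that $\Delta_x(E)$ is nowhere dense for every $x\in E$.
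\end{corollary}

This is a different phenomenon from Falconer's example. In the plane, for instance, our set has dimension $3/2>5/4$, so by \cite{GIOW} some of its pinned distance sets have positive measure.

For large sets, the Main Theorem gives the largest possible set of bad pins, and \eqref{ps} is off by exactly one.

\begin{theorem}\label{exc}
Let $(d+3)/2<s\le d$. The maximum of $\dim\Exc(E)$, over all Borel sets $E\subset\R^d$ of dimension $s$, is $d+1-s$.
\end{theorem}

We prove the Main Theorem in Section \ref{main-sec} and Theorem \ref{exc} in Section \ref{exc-sec}.

We do not determine the exact threshold in Problem \ref{problem}. It now lies between $(d+1)/2$ and the upper bounds quoted above, and Theorem \ref{exc} suggests that $(d+1)/2$ is the truth. Our results do not bear on the pinned problem for positive measure.

\subsection{Projections and dot products}

For the linear analogues of these questions we obtain complete answers. Peres and Schlag \cite{PS} (see also \cite[Chapter 5]{Ma2}) proved that a Borel set $E\subset\R^d$ with $\dim E>2$ satisfies
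\begin{equation}\label{ps-lin}
\dim\{\omega\in S^{d-1}:\omega\cdot E\text{ has empty interior}\}\le d+1-\dim E ,
\end{equation}
where $\omega\cdot E:=\{\omega\cdot y:y\in E\}$. This cannot be improved.

\begin{theorem}\label{proj}
Let $2\le s\le d$. There are compact sets $E\subset\R^d$ and $\Omega\subset S^{d-1}$, of dimensions $s$ and $d+1-s$, such that $\omega\cdot E$ is nowhere dense for every $\omega\in\Omega$.
\end{theorem}

The set $E\cdot E:=\{x\cdot y:x,y\in E\}$ contains an interval when $E$ is compact and $\dim E>(d+1)/2$, by the theorem of Greenleaf, Iosevich and Taylor \cite{GIT}. The directions of the points of $E$ form a set of dimension at least $\dim E-1$. So by \eqref{ps-lin}, the set $x\cdot E$ contains an interval for some $x\in E$ when $\dim E>(d+2)/2$. Both exponents are optimal.

\begin{theorem}\label{dot}
\textup{(i)} There is a compact set $E\subset\R^d$ of dimension $(d+1)/2$ such that $E\cdot E$ is nowhere dense.

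\textup{(ii)} There is a compact set $E\subset\R^d$ of dimension $(d+2)/2$ such that $x\cdot E$ is nowhere dense for every $x\in E$.
\end{theorem}

Part (i) is proved in Section \ref{arith-sec}. Part (ii) and Theorem \ref{proj} are proved in Section \ref{proj-sec}.

\subsection{The unpinned problem and sums of two squares}

The gaps in Corollary \ref{cor} move with the pin, and we cannot decide whether the Mattila--Sj\"olin exponent is sharp for $\Delta(E)$. In Section \ref{squares-sec} we show that a substantial improvement of it would have arithmetic consequences.

\begin{theorem}\label{squares}
Let $1\le s<2$, and suppose that $\Delta(E)$ contains an interval for every compact $E\subset\R^2$ with $\dim E>s$. Then for every $\eps>0$ and all large $n$, the interval $[n,n+n^{1-1/s+\eps}]$ contains a sum of two squares.
\end{theorem}

Any $s<4/3$ would thus improve the exponent $1/4$ in the gap bound of Bambah and Chowla \cite{BC}.

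\subsection{The method and its sources}

Falconer's example thickens the lattice $q^{-1}\Z^d$. It has $q^d$ points in the unit cube, and its squared distances are spaced $q^{-2}$ apart, which gives the exponent $d/2$. Now let $q$ range over the odd primes of size $H$. There are then about $H^{d+1}$ points. Their dot products are no longer well spaced, but they all stay at distance $\gtrsim H^{-2}$ from $1/2$, and this gives the exponent $(d+1)/2$.

The same trick does not apply directly to $|x-y|^2$, whose denominators have size $H^4$. However, inversion about a point $z$ turns the spheres through $z$ into hyperplanes. A pinned gap may depend on the pin, so we are free to place it at $|x-z|$, where the problem becomes bilinear.

The ingredients are classical. The sets are of Jarn\'{\i}k type \cite{Ja}. Kaufman and Mattila \cite{KM} used such sets to show that the projection theorems for dimension and measure are sharp. The Fourier computation with prime denominators goes back to Kaufman \cite{Ka}. Iteration along very sparse scales is as in \cite{Fa}, and in M\'ath\'e's work \cite{Mat} on avoiding polynomial equations, which gives $d/2$ for quadratic ones. The passage from equal distances to incidences with perpendicular bisectors drives \cite[Section 6]{KT}, and we run it in the opposite direction. The converse in the Main Theorem follows the argument of \cite{MS,GIT}. The $L^2$ estimate behind Theorem \ref{exc} is of the kind used by Mattila \cite{Ma0} and Oberlin \cite{Ob}.

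\section{Basic tools}

In this section we work in $\R^m$, and $0<s<m$ unless stated otherwise. All of our sets are obtained by repeatedly multiplying a density by a periodic function. Such a function may have very small support, but it will be close to $1$ in the following sense.

Let $q\ge1$ be real, and let $f(x)=\sum_{k\in q\Z^m}c_k\,e(k\cdot x)$ be smooth. Define
$$D_s(f)^2:=|c_0-1|^2+\sum_{k\ne0}|c_k|^2|k|^{s-m}.$$

\begin{localization}\label{loc}
Let $U\subset\R^m$ be open, let $\mu\in C_c^\infty(U)$, and let $\Phi:U\to\R^m$ be a diffeomorphism onto its image. Then
$$\|\mu\cdot(f\circ\Phi)-\mu\|_s\le C\,D_s(f),$$
where $C$ depends only on $\mu$, $\Phi$ and $s$. It is uniform when $\Phi$ depends smoothly on a parameter in a compact set.
\end{localization}

\begin{proof}
The operator $u\mapsto\mu\cdot(u\circ\Phi)$ is bounded on $H^N$ for each integer $N\ge0$, by the chain rule. Its adjoint has the same form. By duality and interpolation it is bounded for $\|\cdot\|_s$, with the stated uniformity.

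Choose $\chi\in C_c^\infty$ equal to $1$ on $\Phi(\supp\mu)$. It remains to show that $\|\chi(f-1)\|_s\lesssim D_s(f)$. Let $b_k$ be the coefficients of $f-1$. The frequencies are $1$-separated, so $\sum_k|\hat\chi(\xi-k)|\lesssim1$, and Cauchy--Schwarz gives
$$|\widehat{\chi(f-1)}(\xi)|^2\lesssim\sum_k|b_k|^2\,|\hat\chi(\xi-k)| .$$
Since $\int|\hat\chi(\xi-k)|(1+|\xi|)^{s-m}d\xi\lesssim(1+|k|)^{s-m}$, the claim follows.
\end{proof}

Fix a density $\varphi$ of integral $1$ supported in the unit ball. For $q\ge1$ and $\rho>0$ put
$$h_{q,\rho}(x):=(q\rho)^{-m}\sum_{a\in\Z^m}\varphi\Big(\frac{x-a/q}{\rho}\Big)=\sum_{k\in q\Z^m}\hat\varphi(\rho k)\,e(k\cdot x).$$
This function is non-negative, has mean $1$, and is supported within $\rho$ of $q^{-1}\Z^m$.

\begin{combs}\label{comb}
We have $D_s(h_{q,\rho})^2\lesssim q^{-m}\rho^{-s}$, uniformly in $q$ and $\rho$.
\end{combs}

\begin{proof}
The shell $2^j\le|k|<2^{j+1}$ contains $O(2^{jm}q^{-m})$ points of $q\Z^m$. Indeed, it contains none if $2^{j+1}\le q$, and otherwise this is the usual volume bound. Hence
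$$D_s(h_{q,\rho})^2\lesssim q^{-m}\sum_{j\in\Z}2^{js}(1+\rho2^j)^{-m}\lesssim q^{-m}\rho^{-s}.\qedhere$$
\end{proof}

The next lemma passes from refinements to Hausdorff dimension.

\begin{iteration}\label{iter}
Let $0<s\le m$, and let $0<s_1<s_2<\cdots$ tend to $s$. Let $\mu_0$ be a non-zero density, and put $\eta_k:=2^{-k-1}\|\mu_0\|_{s_1}$. Suppose that $\mu_k$ is an $(s_k,\eta_k)$-refinement of $\mu_{k-1}$ for each $k\ge1$. Then $\bigcap_k\supp\mu_k$ contains a compact set of dimension exactly $s$.
\end{iteration}

\begin{proof}
For each $j$ the sequence $\mu_k$ is Cauchy in $\|\cdot\|_{s_j}$. Its limit $\mu$ is a positive distribution, hence a measure, and it is supported in $K:=\bigcap_k\supp\mu_k$. It is non-zero because $\|\mu-\mu_0\|_{s_1}\le\frac12\|\mu_0\|_{s_1}$. It has finite $s_j$-energy for every $j$, so $\dim K\ge s$. If $\dim K>s$, pass to a compact subset of positive and finite $s$-dimensional measure \cite[Chapter 8]{Ma1}.
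\end{proof}

We always apply this lemma in the same way. We list countably many \emph{requirements} on a compact set, each of which is inherited by compact subsets, and we meet the $k$th requirement at the $k$th step. To construct a set of dimension $s$ meeting them all, it therefore suffices to check the following:
\begin{quote}
for each requirement, each density $\mu$ supported in $\supp\mu_0$, and all $s'<s$ and $\eta>0$, some $(s',\eta)$-refinement of $\mu$ has support meeting the requirement.
\end{quote}
For requirements on a pair of sets we run two sequences of densities side by side.

\section{Rationals with odd denominator}\label{arith-sec}

All of the arithmetic is contained in the next proposition. Call a polynomial $P(x,y)$ on $\R^d\times\R^d$ \emph{bi-affine} if it has degree at most one in $x$ and degree at most one in $y$.

\begin{proposition}\label{odd}
Let $1\le s,t\le d$ with $s+t=d+1$. There are smooth non-negative $\Z^d$-periodic functions $f_n,g_n$ of mean $1$, with $f_n=g_n$ if $s=t$, such that the following hold.
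\begin{itemize}
\item[(a)] As $n\to\infty$ we have $D_{s'}(f_n)\to0$ for all $0<s'<s$, and $D_{t'}(g_n)\to0$ for all $0<t'<t$.
\item[(b)] Let $P$ be bi-affine with integer coefficients, let $r$ be a dyadic rational that is not an integer, and let $M>0$. If $n$ is large enough, then $P(x,y)\ne r$ for all $x\in\supp g_n$ and $y\in\supp f_n$ with $|x|,|y|\le M$.
\end{itemize}
\end{proposition}

\begin{proof}
For $n\ge3$ put $\rho:=n^{-d-1}/\log n$. Let $\mathcal P$ and $\mathcal P'$ be the sets of primes in $[n^s,2n^s]$ and $[n^t,2n^t]$ respectively. All of these primes are odd. Define
$$f_n:=\frac1{\#\mathcal P}\sum_{p\in\mathcal P}h_{p,\rho},\qquad g_n:=\frac1{\#\mathcal P'}\sum_{p\in\mathcal P'}h_{p,\rho}.$$

We first prove (a). Write $H:=n^s$, so that $\#\mathcal P\gtrsim H/\log H$ by Chebyshev's estimate. The $k$th Fourier coefficient of $f_n$ is
$$\hat\varphi(\rho k)\,\frac{\#\{p\in\mathcal P:k\in p\Z^d\}}{\#\mathcal P}.$$
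Expand the square of the numerator, and note that $p_1\Z^d\cap p_2\Z^d=p_1p_2\Z^d$ for distinct primes. By Combs \ref{comb},
\begin{align*}
D_{s'}(f_n)^2&=\frac1{(\#\mathcal P)^2}\Big(\sum_pD_{s'}(h_{p,\rho})^2+\sum_{p_1\ne p_2}D_{s'}(h_{p_1p_2,\rho})^2\Big)\\
&\lesssim\rho^{-s'}\big(H^{-d-1}\log H+H^{-2d}\big)\lesssim n^{(d+1)(s'-s)}(\log n)^{d+1}.
\end{align*}
This tends to zero. The argument for $g_n$ is the same.

Now we prove (b). Write $r=u/2^l$ with $u$ odd and $l\ge1$. The points $x$ and $y$ lie within $\rho$ of points $a/p'$ and $b/p$, where $a,b\in\Z^d$, $p'\in\mathcal P'$ and $p\in\mathcal P$. Since $P$ is bi-affine, $P(a/p',b/p)=w/(pp')$ for some integer $w$. The integer $2^lw-upp'$ is odd, so
$$|P(a/p',b/p)-r|\ge\frac1{2^lpp'}\ge2^{-l-2}n^{-d-1}.$$
On the other hand, $|P(x,y)-P(a/p',b/p)|\lesssim\rho=o(n^{-d-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dot}\textup{(i)}]
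Take $s=t=(d+1)/2$. For each dyadic rational $r\notin\Z$, impose the requirement $r\notin E\cdot E$. Given a density $\mu$, consider $\mu f_n$. For large $n$ it is an $(s',\eta)$-refinement of $\mu$, by Proposition \ref{odd}(a) and Localization \ref{loc}. Its support meets the requirement, by Proposition \ref{odd}(b) with $P(x,y)=x\cdot y$. Iteration \ref{iter} now gives a set $E$ of dimension $s$ such that the compact set $E\cdot E$ misses a dense set of numbers.
\end{proof}

\section{Spheres through rational points}\label{main-sec}

In this section we prove the Main Theorem \ref{main}. For $z\in\R^d$ let
$$\Phi_z(y):=\frac{y-z}{|y-z|^2},$$
which is a diffeomorphism from $\R^d\setminus\{z\}$ to $\R^d\setminus\{0\}$. Expanding $|(x-z)-(y-z)|^2$ gives the key identity
\begin{equation}\label{inv}
|x-y|^2-|x-z|^2=2|y-z|^2\Big(\frac12-(x-z)\cdot\Phi_z(y)\Big).
\end{equation}
Thus, for $y\ne z$, we have $|x-y|=|x-z|$ if and only if $(x-z)\cdot\Phi_z(y)=1/2$.

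We can always refine a density $\mu$ so that its support misses a given point $z$. Indeed, let $\zeta$ be a cutoff with $0\le\zeta\le1$ which equals $1$ near the origin. Then $\mu(y)\big(1-\zeta((y-z)/\tau)\big)$ tends to $\mu$ in $L^2$ as $\tau\to0$.

\subsection{Two sets}

For each $z\in\Q^d$ we require of the pair $(E,F)$ that \eqref{avoid} hold for this $z$. Let $\mu,\nu$ be the current densities for $E,F$, and let $s'<s$, $t'<t$ and $\eta>0$. After a preliminary refinement we may assume that $z\notin\supp\mu$. With $f_n,g_n$ as in Proposition \ref{odd}, put
$$\mu'(y):=\mu(y)\,f_n(\Phi_z(y)),\qquad\nu'(x):=\nu(x)\,g_n(x-z).$$
By Proposition \ref{odd}(a) and Localization \ref{loc}, for large $n$ these are an $(s',\eta)$-refinement of $\mu$ and a $(t',\eta)$-refinement of $\nu$.

Let $x\in\supp\nu'$ and $y\in\supp\mu'$. Then $x-z\in\supp g_n$ and $\Phi_z(y)\in\supp f_n$, and both points are bounded independently of $n$. By Proposition \ref{odd}(b), for large $n$ we have $(x-z)\cdot\Phi_z(y)\ne1/2$ for all such $x,y$. By \eqref{inv} the requirement is met, and Iteration \ref{iter} supplies $E$ and $F$.

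\subsection{One set}

Now let $s=t=(d+1)/2$. The same set must serve as both the pins and the points, so we treat the pins one small ball at a time.

Consider the pairs $(z,B)$ in which $z\in\Q^d$ and $B$ is a ball with rational centre and radius such that $z\notin10B$. For each such pair we require that
\begin{equation}\label{req}
z\notin E,\quad\text{and}\quad|x-y|\ne|x-z|\ \text{ for all }x\in E\cap B,\ y\in E .
\end{equation}
These requirements imply \eqref{avoid} with $F=E$. To see this, let $x\in E$ and $z\in\Q^d$. Then $x\ne z$, so $x$ lies in some rational ball $B$ with $z\notin10B$.

Fix $(z,B)$ and a density $\mu$. As before, we may assume that $z\notin\supp\mu$. Choose $\chi\in C_c^\infty(2B)$ with $0\le\chi\le1$ and $\chi=1$ on $B$, and put
$$\mu'(w):=\chi(w)\mu(w)\,f_n(w-z)+(1-\chi(w))\mu(w)\,f_n(\Phi_z(w)).$$
Apply Localization \ref{loc} to $\chi\mu$ and to $(1-\chi)\mu$. This shows that $\mu'$ is an $(s',\eta)$-refinement of $\mu$ for large $n$.

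Let $x,y\in\supp\mu'$ with $x\in B$, and let $r$ be the radius of $B$. If $y\in2B$, then
$$|x-y|<3r<9r\le|x-z|.$$
If $y\notin2B$, then $\chi$ vanishes near $y$ and equals $1$ near $x$. Hence $\Phi_z(y)\in\supp f_n$ and $x-z\in\supp f_n$. By Proposition \ref{odd}(b) and \eqref{inv}, we again have $|x-y|\ne|x-z|$, provided $n$ is large. So $\supp\mu'$ satisfies \eqref{req}, and Iteration \ref{iter} supplies $E$.

\subsection{The converse}

Suppose that $\dim E+\dim F>d+1$. Choose $s,t<d$ with $s+t=d+1$, and probability measures $\mu$ on $E$ and $\nu$ on $F$ with $\|\mu\|_s,\|\nu\|_t<\infty$. These measures have no atoms, so there are distinct points $y_0\in\supp\mu$ and $x_0\in\supp\nu$. Restrict $\mu$ and $\nu$ to small balls about these points. Let $U$ be a small ball about $z_0:=2x_0-y_0$, so that $U$ is separated from both supports.

Write $\delta_0$ for the Dirac mass on $\R$. We use the Sobolev estimate for the Radon transform \cite[Section II.5]{Na}, which says that
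$$\mathcal Ru(X):=\int u(Y)\,\delta_0\big(X\cdot Y-\tfrac12\big)\,dY$$
defines a continuous map from $H^\sigma_{\mathrm{comp}}(\R^d)$ to $H^{\sigma+(d-1)/2}_{\mathrm{loc}}(\R^d\setminus\{0\})$. Here $X\ne0$ is a smooth coordinate on the hyperplanes that miss the origin. We take $\sigma=(s-d)/2$, so that $\sigma+(d-1)/2=(d-t)/2$.

Let $\mu^\eps,\nu^\eps$ be non-negative mollifications of $\mu,\nu$. For $z\in U$ put
$$J_\eps(z):=\iint\delta_0\big((x-z)\cdot\Phi_z(y)-\tfrac12\big)\,\mu^\eps(y)\,\nu^\eps(x)\,dy\,dx .$$
After the changes of variable $X=x-z$ and $Y=\Phi_z(y)$, the estimate for $\mathcal R$ shows that this bilinear expression is $O(\|\mu^\eps\|_s\|\nu^\eps\|_t)$, uniformly in $z\in U$. Since $\mu^\eps\to\mu$ and $\nu^\eps\to\nu$ in these norms, the continuous functions $J_\eps$ converge uniformly on $U$ to a continuous function $J$.

Let $\psi$ be a density supported in $U$ with $\psi(z_0)>0$. By \eqref{inv}, we have $\int J_\eps\psi=\iint W\,\mu^\eps\nu^\eps$, where
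$$W(x,y):=\int2|y-z|^2\,\psi(z)\,\delta_0\big(|x-z|^2-|x-y|^2\big)\,dz .$$
This is a weighted integral of $\psi$ over the sphere with centre $x$ through $y$. It is therefore continuous and non-negative near the supports, and it is positive at $(x_0,y_0)$. Letting $\eps\to0$ gives $\int J\psi>0$. Hence $J(z)\ne0$ for some $z\in U\cap\Q^d$.

If \eqref{avoid} held for this $z$, then by compactness $J_\eps(z)$ would vanish for small $\eps$. This contradiction completes the proof of the Main Theorem.\qed

\section{The set of exceptional pins}\label{exc-sec}

We now prove Theorem \ref{exc}. The value $d+1-s$ is attained, because $F\subset\Exc(E)$ in the Main Theorem.

For the upper bound, let $(d+3)/2<s<d$, and let $\mu$ be a compactly supported probability measure with $\|\mu\|_s<\infty$. It suffices to show that
$$\dim\Exc(\supp\mu)\le d+1-s,$$
since we may then apply Frostman's lemma to $E$ and let $s$ increase to $\dim E$.

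Let $\sigma_r$ be the normalized surface measure on the sphere of radius $r$ about the origin. We regard $\hat\sigma_1$ as a real function of the radius, and recall that
\begin{equation}\label{decay}
|\hat\sigma_1(\lambda)|\lesssim(1+\lambda)^{-(d-1)/2}.
\end{equation}
Let $\mu=\sum_{j\ge0}\mu_j$ be a Littlewood--Paley decomposition into real functions, so that $\|\mu_j\|_{L^2}\lesssim2^{j(d-s)/2}$. Fix a compact interval $I\subset(0,\infty)$, and define the continuous functions
$$M_j(x):=\sup_{r\in I}|\mu_j*\sigma_r(x)| .$$

\begin{lemma}\label{max}
Let $0<t\le(d-1)/2$, and let $\nu$ be a compactly supported probability measure of finite $t$-energy. Then for $j\ge1$,
$$\int M_j\,d\nu\lesssim2^{j(d+1-s-t)/2}.$$
\end{lemma}

\begin{proof}
Put $R:=2^j$. Choose Borel functions $r(x)\in I$ and $a(x)\in\{\pm1\}$ such that $M_j(x)\le2a(x)\,\mu_j*\sigma_{r(x)}(x)$. Then
$$\int M_j\,d\nu\le2\int\hat\mu_j(\xi)G(\xi)\,d\xi,\qquad G(\xi):=\int a(x)\,\hat\sigma_1(r(x)|\xi|)\,e(x\cdot\xi)\,d\nu(x).$$
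We estimate $G$ in $L^2$ on the annulus $|\xi|\sim R$ which supports $\hat\mu_j$. Expand the square and use polar coordinates. The angular integral of $e((x-\tilde x)\cdot\xi)$ is a constant multiple of $\hat\sigma_1(|\xi||x-\tilde x|)$. Using \eqref{decay} three times, we obtain
\begin{align*}
\int_{|\xi|\sim R}|G|^2&\lesssim\iint\int_{\lambda\sim R}\big|\hat\sigma_1(r(x)\lambda)\,\hat\sigma_1(r(\tilde x)\lambda)\,\hat\sigma_1(\lambda|x-\tilde x|)\big|\,\lambda^{d-1}\,d\lambda\,d\nu(x)\,d\nu(\tilde x)\\
&\lesssim R\iint(1+R|x-\tilde x|)^{-(d-1)/2}\,d\nu(x)\,d\nu(\tilde x)\lesssim R^{1-t}.
\end{align*}
The lemma now follows from Cauchy--Schwarz.
\end{proof}

Let $X_I$ be the Borel set on which $\sum_jM_j=\infty$. We claim that $\dim X_I\le d+1-s$. Suppose not. Since $d+1-s<(d-1)/2$, we can choose $t$ with
$$d+1-s<t<\min\{\dim X_I,(d-1)/2\},$$
and a probability measure $\nu$ of finite $t$-energy compactly supported in $X_I$. Lemma \ref{max} then gives $\int\sum_jM_j\,d\nu<\infty$, which is absurd.

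Let $X$ be the union of the sets $X_I$ over $I=[1/l,l]$, $l\ge2$, so that $\dim X\le d+1-s$. For $x\notin X$, the series $u_x(r):=\sum_j\mu_j*\sigma_r(x)$ converges locally uniformly to a continuous function on $(0,\infty)$. For every $\psi\in C_c^\infty(0,\infty)$ we have
$$\int\psi(|x-y|)\,d\mu(y)=\sum_j\int\psi(|x-y|)\mu_j(y)\,dy=|S^{d-1}|\int\psi(r)\,u_x(r)\,r^{d-1}\,dr .$$
As $\mu$ has no atom at $x$, the function $u_x$ is not identically zero. It is therefore positive on some interval, and this interval lies in $\Delta_x(\supp\mu)$. Thus $\Exc(\supp\mu)\subset X$, which proves Theorem \ref{exc}.\qed

\section{Projections and pinned dot products}\label{proj-sec}

We parameterize directions by $\theta\in\R^{d-1}$, and write $\pi_\theta(y):=\theta\cdot y'+y_d$.

Proposition \ref{odd} supplies many hyperplanes that miss $\supp f_n$. Large numbers of them are parallel, however, and here we need to count directions. We separate the directions by a generic projective transformation, a device also used in \cite[Section 6]{KT}. For $v\in\R^{d-1}$ with $|v|\le1/8$, let
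$$\Psi_v(y):=\frac y{1-v\cdot y'}.$$
This is a diffeomorphism of the ball $|y|<4$ onto its image, and it depends smoothly on $v$.

Fix $2\le s\le d$, put $t:=d+1-s\le d-1$, and let $f_n,g_n$ be as in Proposition \ref{odd}.

\begin{lemma}\label{shear}
Let $I$ be a bounded open interval and let $0<t'<t$. There are vectors $v_n$ with $|v_n|\le1/8$, and smooth non-negative $\Z^{d-1}$-periodic functions $G_n$ with $D_{t'}(G_n)\to0$, such that the following holds for large $n$. For each $\theta\in\supp G_n$ with $|\theta|\le2$ there is $c\in I$ such that
$$\pi_\theta(y)\ne c\qquad\text{whenever }|y|\le2\text{ and }\Psi_{v_n}(y)\in\supp f_n .$$
\end{lemma}

\begin{proof}
Let $\beta$ be a density of integral $1$ supported in $I$, and put
$$G_{n,v}(\theta):=\int g_n\big(\theta-cv,\,c-\tfrac12\big)\,\beta(c)\,dc .$$
If $\theta\in\supp G_{n,v}$, then by compactness there is $c\in\supp\beta$ such that $x:=(\theta-cv,c-\frac12)$ lies in $\supp g_n$. Writing $Y:=\Psi_v(y)$, we have
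$$\pi_\theta(y)-c=(1-v\cdot y')\big(x'\cdot Y'+Y_d-x_d-\tfrac12\big).$$
The polynomial $x'\cdot Y'+Y_d-x_d$ is bi-affine with integer coefficients, and $x$ and $Y$ are bounded uniformly in $n$ and $v$. By Proposition \ref{odd}(b), the right-hand side is non-zero when $Y\in\supp f_n$ and $n$ is large. This gives the last assertion for every $v$.

It remains to choose $v$. The Fourier coefficients of $G_{n,v}$ are
$$\hat G_{n,v}(k')=\sum_{k_d\in\Z}(-1)^{k_d}\,\hat g_n(k',k_d)\,\hat\beta(k'\cdot v-k_d).$$
By the rapid decay of $\hat\beta$ and Cauchy--Schwarz, we have $|\hat G_{n,v}(0)-1|\lesssim D_{t'}(g_n)$. For $k'\ne0$, Cauchy--Schwarz gives
$$|\hat G_{n,v}(k')|^2\lesssim\sum_{k_d}|\hat g_n(k)|^2\,|\hat\beta(k'\cdot v-k_d)| .$$
We claim that for $k'\ne0$,
$$|k'|^{t'-(d-1)}\int_{|v|\le1/8}|\hat\beta(k'\cdot v-k_d)|\,dv\lesssim|k|^{t'-d}.$$
If $|k_d|\le|k'|$, the integral is $O(|k'|^{-1})$ and $|k'|$ is comparable to $|k|$. If $|k_d|>|k'|$, then $|k'\cdot v-k_d|\ge|k_d|/2$, so the integral is $O(|k|^{-d})$, while the first factor is at most $1$. This proves the claim.

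Summing over $k$, we obtain
$$\int_{|v|\le1/8}D_{t'}(G_{n,v})^2\,dv\lesssim D_{t'}(g_n)^2\to0 .$$
Choose $v_n$ for which the integrand is at most its average, and put $G_n:=G_{n,v_n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Start with non-zero densities supported in the unit balls of $\R^d$ and $\R^{d-1}$. For each bounded open interval $I$ with rational endpoints, we require of the pair $(E,\Theta)$ that $I\not\subset\pi_\theta(E)$ for all $\theta\in\Theta$.

Given the current densities $\mu,\nu$, put
$$\mu':=\mu\cdot(f_n\circ\Psi_{v_n}),\qquad\nu':=\nu\,G_n .$$
For large $n$ these are refinements of the required quality, by Localization \ref{loc} and its uniformity in $v$. Their supports meet the requirement, by Lemma \ref{shear}. Iteration \ref{iter} gives $E$ and $\Theta$, of dimensions $s$ and $t$. Let $\Omega$ be the set of unit vectors in the directions $(\theta,1)$, $\theta\in\Theta$.
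\end{proof}

\begin{proof}[Proof of Theorem \ref{dot}\textup{(ii)}]
Take $s=(d+2)/2$, so that $t=d/2=s-1$. Start with a non-zero density supported in the ball $K$ of radius $1/2$ about $(0,\dots,0,1)$. For $x\in K$ put $\theta(x):=x'/x_d$. Then $|\theta(x)|\le1$ and $x\cdot y=x_d\,\pi_{\theta(x)}(y)$.

Consider the pairs $(B,I)$, consisting of a rational ball and a bounded rational open interval, such that
\begin{equation}\label{sep}
\pi_{\theta(x)}(y)\notin I\qquad\text{for all }x\in B\cap K,\ y\in2B .
\end{equation}
For each such pair we require that $I\not\subset\pi_{\theta(x)}(E)$ for all $x\in E\cap B$. These requirements suffice. Indeed, given $x\in E$, every interval contains a rational interval $I$ whose closure misses $\pi_{\theta(x)}(x)$. Then \eqref{sep} holds for all small rational balls $B$ containing $x$.

Fix $(B,I)$, a density $\mu$ supported in $K$, and $s'<s$. We may assume that $s'>1$. Apply Lemma \ref{shear} with $t':=s'-1$. Choose $\chi\in C_c^\infty(2B)$ with $0\le\chi\le1$ and $\chi=1$ on $B$, and put
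$$\mu':=\chi\mu\cdot(G_n\circ\theta)+(1-\chi)\mu\cdot(f_n\circ\Psi_{v_n}).$$
Regard $G_n$ as a function on $\R^d$ which does not depend on the last variable. Since $s'-d=t'-(d-1)$, its $D_{s'}$ in $\R^d$ equals its $D_{t'}$ in $\R^{d-1}$. Moreover $x\mapsto(\theta(x),x_d)$ is a diffeomorphism on $K$. So by Localization \ref{loc}, $\mu'$ is an $(s',\eta)$-refinement of $\mu$ for large $n$.

Let $x\in\supp\mu'\cap B$. Then $\theta(x)\in\supp G_n$, and we let $c\in I$ be given by Lemma \ref{shear}. For $y\in\supp\mu'$ we have $\pi_{\theta(x)}(y)\ne c$: this follows from \eqref{sep} if $y\in2B$, and from the lemma otherwise. The requirement is met, and Iteration \ref{iter} finishes the proof.
\end{proof}

\section{Unpinned intervals imply short gaps between sums of two squares}\label{squares-sec}

We finally prove Theorem \ref{squares}. Suppose that its conclusion fails. Then there is $\sigma\in(s,2]$ such that, for infinitely many $n$, the interval $[n,n+N]$ with $N:=n^{1-1/\sigma}$ contains no sum of two squares. We shall construct a compact set $E\subset\R^2$ of dimension $\sigma$ with no positive rational distance. This contradicts the hypothesis.

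For each rational $r>0$, impose the requirement $r\notin\Delta(E)$. For large $n$ as above, put
$$q:=\frac{\sqrt{n+N/2}}r,\qquad\rho:=\frac{rN}{20n}.$$
Every distance in $q^{-1}\Z^2$ has the form $r\sqrt u$, where $u=l/(n+N/2)$ and $l$ is a sum of two squares. Since $l\notin[n,n+N]$, we have $|u-1|\ge N/(3n)$. Using $|\sqrt u-1|\ge\frac13\min\{|u-1|,1\}$, we see that the distance differs from $r$ by at least $rN/(9n)>2\rho$. Hence no two points of $\supp h_{q,\rho}$ are at distance $r$.

On the other hand, for $s'<\sigma$, Combs \ref{comb} gives
$$D_{s'}(h_{q,\rho})^2\lesssim q^{-2}\rho^{-s'}\lesssim n^{s'/\sigma-1}\to0 .$$
By Localization \ref{loc}, for any given density $\mu$ and large $n$, the product $\mu\,h_{q,\rho}$ is an $(s',\eta)$-refinement of $\mu$ which meets the requirement. Iteration \ref{iter} now produces $E$.\qed

\end{document}
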